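\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title[Simulated annealing for the hardcore model]{Simulated Annealing for the Hardcore Model on the $d$-regular Random Graph Stops at the Reconstruction Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Statistical physics predicts that local Markov chains on a sparse random graph leave equilibrium at the reconstruction threshold and then make little further progress. We prove this to leading order for the hardcore model, for runs of exponential length started from the empty set. On the random $d$-regular graph, the Glauber dynamics with any nondecreasing sequence of fugacities between $1$ and $d^{O(1)}$ has density $(1+o_d(1))\frac{\log d}{d}$ at all times between $n$ and $e^{n/d}$, although the equilibrium density can be twice as large. On $G(n,1/2)$, the same method shows that the Metropolis process started from the empty clique finds neither a clique of size $(1+\varepsilon)\log_2 n$ nor a planted clique of size $n^{1-\varepsilon}$ in polynomial time, at any temperature. This completes the answer to a question of Jerrum.
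\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the natural dynamics of the hardcore model on a random graph and the size of the independent sets that it finds. For large $d$ the random $d$-regular graph has independent sets of density $(2-o_d(1))\frac{\log d}{d}$ \cite{FL}, while the known efficient algorithms reach only half of that. Bhatnagar, Sly and Tetali \cite{BST} showed that the hardcore measure on this graph acquires long range correlations at the reconstruction threshold of the tree. Their bound and that of Brightwell and Winkler \cite{BW} place the threshold at density and fugacity
\[
\alpha_R=\frac{\log d+(1+o_d(1))\log\log d}{d},\qquad \lambda_R=(\log d)^{2+o_d(1)} .
\]
Much of the interest in this threshold comes from the prediction \cite{KMRSZ,AC} that local search stalls there. As far as we know, the rigorous evidence for Markov chains applies either to runs of about linear length or to specially chosen initial states. It does not exclude that simulated annealing, started from the empty set, finds a nearly maximum independent set in $n^2$ steps. We show that annealing remains at density $(1+o_d(1))\alpha_R$ for an exponentially long time.

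Let $G=(V,E)$ be a graph on $n$ vertices. The \emph{hardcore measure} with fugacity $\lambda$ gives an independent set $S$ probability proportional to $\lambda^{|S|}$. A vertex is \emph{free} for $S$ if it is not in $S$ and has no neighbor in $S$. Given $0<b\le a\le 1$, let $P_{a,b}$ be the following update. Choose a uniformly random vertex $v$. If $v$ is free, add it with probability $a$, and if $v\in S$, delete it with probability $b$. This update is reversible for the hardcore measure with $\lambda=a/b$. The \emph{Glauber dynamics} has $(a,b)=(\frac{\lambda}{1+\lambda},\frac1{1+\lambda})$ and the \emph{Metropolis process} has $(a,b)=(1,\frac1\lambda)$.

We allow the fugacity $\lambda_t$ at step $t$ to increase with $t$, as in simulated annealing. The state after $t$ steps is $X_t$, and always $X_0=\varnothing$. Logarithms are natural unless a base is shown. ``With high probability'' refers to the graph and the chain together, as $n\to\infty$.

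\begin{maintheorem}\label{thm:regular}
There are absolute constants $C$ and $d_0$ such that the following holds for $d\ge d_0$. Run the Glauber dynamics or the Metropolis process on the random $d$-regular graph with fugacities $1\le\lambda_1\le\lambda_2\le\dots\le\Lambda$. With high probability, for all $n\le t\le e^{n/d}$,
\[
\log d-8\log\log d\;\le\;\frac dn\,|X_t|\;\le\;\log d+C\sqrt{\log\log d\cdot\log(\Lambda\log d)} .
\]
The upper bound holds for $t<n$ as well.
\end{maintheorem}

Thus the density of $X_t$ is $(1+o_d(1))\frac{\log d}d$ whenever $\log\Lambda=o(\log^2d/\log\log d)$, and in particular whenever $\Lambda$ is polynomial in $d$. Equilibrium is very different. By \cite[Theorem 1]{BST}, for $1\le\lambda\le d^{1-\varepsilon}$ the mean density of the hardcore measure tends to
\[
\frac{\log d+\log\lambda-\log\log d+O(1)}{d}.
\]
It increases with $\lambda$, and at $\lambda=d$ it is already $(2-o_d(1))\frac{\log d}{d}$. Theorem~\ref{thm:regular} shows that the dynamics fails to reach the equilibrium density as soon as $\lambda$ exceeds a fixed power of $\lambda_R$.

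The proof also applies to the binomial random graph $G(n,p)$, uniformly in $p\le 1/2$. When the degree is large enough and the running time is polynomial, no bound on the fugacity is needed.

\begin{maintheorem}\label{thm:dense}
Fix $K,\varepsilon>0$ and suppose that $\exp((\log n)^{1/2+\varepsilon})\le np\le n/2$. Run the Glauber dynamics or the Metropolis process on $G(n,p)$ with any nondecreasing fugacities $\lambda_t\ge1$. With high probability,
\[
|X_t|\le(1+o(1))\log_{1/(1-p)}(np)\qquad\text{for all }t\le n^K .
\]
\end{maintheorem}

Passing to the complement turns the case $p=1/2$ into the clique problem studied by Jerrum \cite{Jer}, who asked for a lower bound from the empty initial state. The next theorem gives one at every temperature, even when a large solution is planted.

\begin{maintheorem}\label{thm:planted}
Fix $\gamma<1$ and $K,\delta>0$. Let $G$ be obtained from $G(n,1/2)$ by deleting all edges inside a uniformly random set $\Pi$ of a given size at most $n^\gamma$. Run the Glauber dynamics or the Metropolis process on $G$ with any nondecreasing fugacities $\lambda_t\ge 1$. With high probability, for all $t\le n^K$,
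\[
|X_t|\le\log_2n+O\big((\log n)^{3/4}\big)\qquad\text{and}\qquad|X_t\cap\Pi|<\delta\log_2n .
\]
\end{maintheorem}

Three things are not proved here. For fixed $d$ we do not cover fugacities beyond $\exp(o(\log^2d/\log\log d))$. We do not cover schedules that repeatedly lower and raise the fugacity. Finally, we expect the error term in the upper bound of Theorem~\ref{thm:regular} to be $O(\log\log d)$ for every $\Lambda$, but we obtain this only for $\Lambda=(\log d)^{O(1)}$.

\subsection{Related work}
Jerrum \cite{Jer} proved that on $G(n,1/2)$, at every fugacity, there is an initial state from which the Metropolis process needs superpolynomial time to reach a clique of size $(1+\varepsilon)\log_2n$. Chen, Mossel and Zadik \cite{CMZ} extended this to planted cliques of size $n^\gamma$ for all $\gamma<1$. They also treated the empty initial state when $\log\lambda=o(\log n)$ or $\log\lambda=\omega(\log n)$, and left the general case $\log\lambda=\Theta(\log n)$ open. Only in this remaining range does the stationary measure favor large cliques while the chain can still delete vertices in polynomial time. It corresponds to $\lambda=d^{\Theta(1)}$ in Theorem~\ref{thm:regular}.

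For sparse random graphs, Coja-Oghlan and Efthymiou \cite{CE} showed that the independent sets of density $(1+\varepsilon)\frac{\log d}d$ are shattered, and they deduced an exponential lower bound on the worst case mixing time. Slow mixing does not by itself prevent a chain from finding a large independent set. In the positive direction, the Glauber dynamics mixes rapidly on the random regular graph for $\lambda=O(d^{-1/2})$ \cite{CCCYZ,GJMPPS}. It also finds independent sets of density $(1-o_d(1))\frac{\log d}d$ in all triangle-free graphs of maximum degree $d$ \cite{LMRRW}; see \cite{DT} for extensions. The lower bound in Theorem~\ref{thm:regular} is elementary, and the contribution of this paper is the upper bound.

\subsubsection{Overlap gaps and stable algorithms}
Following Gamarnik and Sudan \cite{GS}, Rahman and Vir\'ag \cite{RV} proved that local algorithms cannot exceed density $(1+o_d(1))\frac{\log d}d$. Wein \cite{Wein} and Huang and Sellke \cite{HS} proved the same for low degree polynomials. These arguments require the output to be stable under small changes of the input. A run of $O(n)$ Glauber steps has this property, since it is essentially a local algorithm, but no such stability is known for long runs. Our proof uses reversibility in place of stability.

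\subsection{Annealing chains}\label{s:chains}
We treat two random graphs together. One is the random $d$-regular graph, with $d$ fixed and $n$ sufficiently large. The other is $G(n,p)$ with $p\le1/2$, for which we define $d=-n\log(1-p)$. In both cases $d$ is assumed to exceed a large absolute constant, and we write
\[
q=\frac dn,\qquad s=\frac nd\ge 1,\qquad L=\log d,\qquad \ell=\log\log d,\qquad N(j)=\frac{n^j}{j!}\,e^{-q\binom j2}.
\]
Sizes of sets are naturally measured in units of $s$. The quantity $N(j)$ approximates the expected number of independent sets of size $j$.

Our upper bounds hold for a class of chains that may also move along plateaus.

\begin{definition}
An \emph{exchange} is a doubly stochastic matrix $Q$ on the independent sets of $G$ such that $Q(S,S')=0$ unless $|S|=|S'|$ and $|S\setminus S'|\le s$. An \emph{annealing chain} starts at $X_0=\varnothing$, and its $t$-th transition matrix is a convex combination of some $P_{a_t,b_t}$ and some exchange $Q_t$. The fugacities $\lambda_t=a_t/b_t\ge1$ must be nondecreasing. All these choices may depend on $G$ in any way.
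\end{definition}

For instance, the chain may slide an occupied vertex to a neighbor by a symmetric rule, or apply a permutation of the above kind that was found by exhaustive search.

\subsection{Outline of the proof}
Say that a set of size $(L+x)s$ has height $x$. Below height $-6\ell$ every independent set has at least nearly the typical number of free vertices. The chain therefore passes through these heights quickly and arrives almost uniformly spread out. Afterwards it can concentrate, but reversibility limits the rate. At height $x$ its law exceeds the uniform law by at most a factor of about $\Lambda^{(x+O(\ell))s}$. We prove this in Section~\ref{sec:law}. Combining reversibility with a drift estimate for the size is an idea of Chen, Mossel and Zadik \cite{CMZ}, which we adapt to changing fugacities.

To reach height $g$, the chain must visit a \emph{gateway} in the sense of Jerrum \cite{Jer}. This is a set at some lower height $x$ from which height $g$ can be reached without going back down. Gateways form a fraction at least about $e^{-g^2s/2}$ of the sets at height $x$, because the subsets of sets of height $g$ are gateways. If $x$ is comparable to $g$, this is not small enough to offset the factor $\Lambda^{xs}$ unless $\log\Lambda=O(g)$. Our main estimate, Proposition~\ref{prop:gateways}, shows that the fraction is $e^{-\Omega(g^2s)}$ already for $x=O(\ell)$. Comparing $g^2$ with $\ell\log\Lambda$ then gives Theorem~\ref{thm:regular}.

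The difficulty is that the path leaving a gateway may be very long and may wander anywhere. In Section~\ref{sec:gateways} we take a first moment over snapshots of the path, each containing a prescribed number of previously unseen vertices, as in the overlap gap argument of Wein \cite{Wein}. Above height $O(\ell)$, the non-edges that a new vertex requires outweigh the number of ways to choose it. It remains to pay for old vertices, which can leave and return between snapshots in many ways. We choose the snapshots at last exit times on a hierarchy of scales. This guarantees that every snapshot retains some recently introduced vertices, and these must be non-adjacent to the old vertices that have moved. The resulting non-edges pay for the moves.

Section~\ref{sec:trap} proves Theorems~\ref{thm:regular} and~\ref{thm:dense}, together with a general tradeoff between time and size. Section~\ref{sec:planted} proves Theorem~\ref{thm:planted}. Two routine estimates for the random graph are deferred to Section~\ref{sec:tech}.

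\section{Upper bound on the law of the chain}\label{sec:law}

Fix a parameter $r$ with
\begin{equation}\label{eq:r}
\ell\le r\le L/10,\qquad r^2s\ge\log n,
\end{equation}
and put
\[
T=\lfloor e^{r^2s}\rfloor,\qquad k_0=\lfloor(L-6r)s\rfloor,\qquad k_-=k_0-\lceil rs\rceil,\qquad f_j=(1-1/L)\,ne^{-qj}.
\]
For $j\le k_0$ we have
\begin{equation}\label{eq:f}
f_j\ge\tfrac12e^{6r}s\qquad\text{and}\qquad j\le Ls\le e^rs .
\end{equation}
The only property of the graph used in this section is the following, which is proved in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:free}
With probability at least $1-e^{-r^2s}$,
\begin{equation}\label{eq:free}
\text{every set of $j\le k_0$ vertices has at least $f_j$ free vertices.}
\end{equation}
\end{lemma}

For the rest of the section, $G$ is a fixed graph satisfying \eqref{eq:free} and $(X_t)$ is an annealing chain on $G$. Let $\tau$ be the first time that $|X_t|=k_0$, and let $\sigma$ be the first time after $\tau$ that $|X_t|=k_-$. Note that $|X_t|$ changes by at most one in each step.

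\begin{lemma}\label{lem:drift}
We have $\P(\sigma\le T)\le e^{-r^2s}$. For the Glauber dynamics and the Metropolis process, we also have $\P(\tau>n)\le e^{-r^2s}$.
\end{lemma}

\begin{proof}
Let $\phi(S)=\exp(3r(k_0-|S|)_+)$. Exchanges do not change $\phi$. Suppose that $|S|=j<k_0$ and that $S$ has $f\ge f_j$ free vertices. By \eqref{eq:f} we have $f\ge4je^{3r}$. Since $b\le a$, the expected change in $\phi$ under $P_{a,b}$ is
\begin{equation}\label{eq:drift}
\frac{\phi(S)}n\Big(bj(e^{3r}-1)-af(1-e^{-3r})\Big)\le-\frac{af}{4n}\,\phi(S).
\end{equation}
If $|S|\ge k_0$, the expected change is at most $e^{3r}$. Hence $\phi(X_t)-te^{3r}$ is a supermartingale. We start it at time $\tau$, when $\phi=1$, and stop it at $\sigma$ or after $T$ further steps. This gives
\[
\P(\sigma\le T)\le(1+Te^{3r})\,e^{-3r^2s}\le e^{-r^2s}.
\]
For the two named chains $a\ge1/2$ and there are no exchanges. By \eqref{eq:f} and \eqref{eq:drift},
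\[
\P(\tau>n)\le\E[\phi(X_n);\tau>n]\le e^{3rk_0}\Big(1-\frac{e^{6r}s}{16n}\Big)^n\le e^{-r^2s}.\qedhere
\]
\end{proof}

Next we bound the probability of each individual state. Define
\[
w_0=1,\qquad w_j=\frac{j\,w_{j-1}}{(1-1/L)f_j}\quad(1\le j\le k_0).
\]
By \eqref{eq:f}, $w_j\le w_{j-1}/L$. Multiplying out the recursion gives
\begin{equation}\label{eq:wN}
w_jN(j)=e^{qj}(1-1/L)^{-2j}\le d\,e^{4s}\qquad(j\le k_0).
\end{equation}

\begin{lemma}\label{lem:pointwise}
Let $S$ be an independent set of size $j$.
\begin{enumerate}[a)]
\item If $j<k_0$, then $\P(X_t=S,\ t<\tau)\le w_j$ for all $t\ge0$.
\item For all $t\ge1$, $\;\P(X_t=S,\ \tau\le t<\sigma)\le t\,w_{k_0}\lambda_t^{\,j-k_-}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) holds at $t=0$, and we proceed by induction. An exchange preserves any upper bound that depends only on the size, so it is enough to consider $P_{a,b}$. If $S$ has $f\ge f_j$ free vertices, its mass after this update is at most
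\[
w_j\Big(1-\frac{bj+af}n\Big)+\frac{aj}n\,w_{j-1}+\frac{bf}n\,w_{j+1},
\]
where the middle term is absent if $j=0$. Now $jw_{j-1}\le(1-1/L)fw_j$ and $bw_{j+1}\le aw_j/L$. The last two terms therefore sum to at most $afw_j/n$, and the whole expression is at most $w_j$.

It follows from a) that for $|S|=k_0$,
\begin{equation}\label{eq:entrance}
\P(X_t=S,\ \tau=t)\le\frac{k_0}n\,w_{k_0-1}\le w_{k_0}.
\end{equation}
For b), let $\mu_t(S)=\P(X_t=S,\ \tau\le t<\sigma)$, so that $\mu_0=0$. The measure $\mu_{t-1}$ is supported on sets of size greater than $k_-$. Since the fugacities are nondecreasing, the induction hypothesis gives
\[
\mu_{t-1}(S)\le(t-1)\,w_{k_0}\lambda_t^{|S|-k_-}\qquad\text{for all }S.
\]
The right side is invariant under the $t$-th transition matrix. So the paths with $\tau\le t-1$ contribute at most this amount to $\mu_t(S)$. By \eqref{eq:entrance} and $\lambda_t\ge1$, the paths with $\tau=t$ contribute at most $w_{k_0}\lambda_t^{|S|-k_-}$.
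\end{proof}

\begin{proposition}\label{prop:hit}
Suppose that $\lambda_t\le\Lambda$ for all $t$, and let $\mathcal A$ be a family of independent sets of size $j$. Then
\[
\P\big(X_t\in\mathcal A\text{ for some $t\le T$ with }t<\sigma\big)\le\frac{|\mathcal A|}{N(j)}\;e^{4r^2s}\,\big(e^{7r}\Lambda\big)^{(j-k_-)_+}.
\]
\end{proposition}

\begin{proof}
The ratio $N(i+1)/N(i)=ne^{-qi}/(i+1)$ is at least $1$ for $i<k_0$ and at most $e^{7r}$ for $i\ge k_0$. Hence $N(j)\le N(k_0)e^{7r(j-k_-)_+}$. Sum both parts of Lemma~\ref{lem:pointwise} over $t\le T$ and $S\in\mathcal A$, and use \eqref{eq:wN}. This gives the stated bound with $(1+T+T^2)\,d\,e^{4s}$ in place of $e^{4r^2s}$. The former is smaller, because $T\le e^{r^2s}$ and $d\le n\le e^{r^2s}$.
\end{proof}

\section{First moment of the number of gateways}\label{sec:gateways}

Fix $g$ with $5\le g\le L$, and set
\[
y=\lceil300\,\ell s\rceil,\qquad k=\lceil Ls\rceil+4y,\qquad k_1=k+\lfloor s\rfloor,\qquad k_2=k_1+\lceil gs\rceil .
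\]

\begin{definition}
A \emph{route} is a sequence $Z_0,\dots,Z_R$ of subsets of $V$, each obtained from the previous one by adding or deleting one vertex, such that $|Z_0|=k_1$, $|Z_R|=k_2$ and $|Z_t|\ge k$ for all $t$. A \emph{gateway} is the first set of a route all of whose sets are independent in $G$. The family of gateways is denoted by $\W$.
\end{definition}

There is no restriction on the length $R$.

\begin{proposition}\label{prop:gateways}
There is an absolute constant $C_1$ such that
\[
\E|\W|\le N(k_1)\exp\big(C_1\ell^2s-g^2s/5\big).
\]
\end{proposition}

The randomness of the graph enters only through the next lemma, proved in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:avoid}
Let $U\subseteq V$ with $|U|\le L^3s$, and let $F$ be a set of pairs of distinct vertices of $U$. Then $\P(F\cap E=\varnothing)\le e^{3s-q|F|}$.
\end{lemma}

\subsection{Snapshots of a route}
This subsection and the next are deterministic and do not involve $G$. For $i\ge1$, let $h(i)$ be the largest integer $h$ such that $8^h$ divides $i$. Put $y_h=2^hy$ and $M^*=\lceil L^2\rceil$.

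Given a route, set $t_0=0$ and $S_0=Z_0$. Having chosen $S_0,\dots,S_{i-1}$, with union $U_{i-1}$, define
\[
t_i=\max\big\{t\le R:\ |Z_t\setminus U_{i-1}|\le y_{h(i)}\big\},\qquad S_i=Z_{t_i}.
\]
Then $t_i>t_{i-1}$ provided that $t_{i-1}<R$. Stop at the first index $M$ for which $t_M=R$ or $M=M^*$. We call $(S_0,\dots,S_M)$ a \emph{snapshot sequence}. For $1\le i\le M$ let
\[
\nu_i=|S_i\setminus U_{i-1}|,\qquad D_i=\min_{j<i}|S_i\triangle S_j| .
\]
We always have $\nu_i\le y_{h(i)}$. If $i<M$, then $t_i<R$. Since $t_i$ is a last exit time and each step adds at most one vertex, it follows that
\begin{equation}\label{eq:lastexit}
\nu_i=y_{h(i)}\qquad\text{and}\qquad|S_j\setminus U_{i-1}|\ge y_{h(i)}\quad\text{for all }j\ge i .
\end{equation}
At most $M8^{-h}$ indices $i\le M$ have $h(i)=h$. Therefore
\begin{equation}\label{eq:sums}
(M-1)y\le\sum_{i=1}^M\nu_i\le\sum_{i=1}^My_{h(i)}\le\tfrac43My,\qquad\sum_{i=1}^M\nu_i^2\le2My^2 .
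\end{equation}
In particular, the union $U=U_M$ has size at most $k_1+\frac43M^*y\le L^3s$.

\subsection{The non-edges forced by the snapshots}
For $u\in U$, let $\iota(u)$ be the first index $i$ with $u\in S_i$. We say that $u$ is \emph{born} at $\iota(u)$. Order $U$ by birth, breaking ties by a fixed order on $V$, and write $v\prec u$ if $v$ comes before $u$. For each index $i$ with $u\in S_i$, consider the set
\[
\{v\in S_{\iota(u)}\cup S_i:\ v\prec u\}.
\]
Let $\Gamma(u)$ be a largest one of these sets, taking the first $i$ in case of ties, and let
\[
F=\big\{\{u,v\}:\ u\in U,\ v\in\Gamma(u)\big\}.
\]
Every pair in $F$ lies inside some snapshot. So if the snapshots are independent in $G$, then $F\cap E=\varnothing$.

The vertices of $S_0$ contribute $\binom{k_1}2$ pairs to $F$. A vertex $u$ born at $i\ge1$ has $|\Gamma(u)|\ge|S_i\cap U_{i-1}|\ge k-\nu_i$. Define its \emph{excess}, and the total excess, by
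\[
\xi(u)=|\Gamma(u)|-(k-\nu_{\iota(u)})\ge0,\qquad\Xi=\sum_{u\in U\setminus S_0}\xi(u).
\]
Then
\begin{equation}\label{eq:F}
|F|=\binom{k_1}2+\sum_{i=1}^M\nu_i(k-\nu_i)+\Xi .
\end{equation}
The following lemma is the main step. It says that the excess is large if old vertices move a great deal, and also if the route has been followed to its end.

\begin{lemma}\label{lem:excess}
For every snapshot sequence the following hold.
\begin{enumerate}[a)]
\item $\displaystyle\sum_{i=1}^MD_i\le\frac{28\,\Xi}y+7My$.
\item If $t_M=R$, then $q\,\Xi\ge\frac25g^2s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $1\le i\le M$ and write $h=h(i)$. Let $i^-\ge0$ be the largest multiple of $8^{h+1}$ that is less than $i$. We claim that
\begin{equation}\label{eq:Di}
D_i\le5y_h+\frac2{y_h}\sum_{u\notin S_0:\ i^-\le\iota(u)<i}\xi(u).
\end{equation}
Let $B$ be the set of vertices of $S_i$ born at one of the indices $1,\dots,i-1$. If $|B|<y_h$, then $|S_i\setminus S_0|\le2y_h$, and
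\[
D_i\le|S_i\triangle S_0|=2|S_i\setminus S_0|+|S_0|-|S_i|\le4y_h+s\le5y_h .
\]
So we may assume that $|B|\ge y_h$. Let $B'$ consist of the last $y_h$ elements of $B$ in the order $\prec$.

Every vertex of $B'$ is born at $i^-$ or later. This is clear if $i^-=0$. If $i^-\ge1$, then $h(i^-)\ge h+1$, so by \eqref{eq:lastexit} at least $2y_h$ vertices of $S_i$ are born at $i^-$ or later. At most $y_h$ of them are born at $i$, and the others lie in $B$.

Take $u\in B'$ and let $j=\iota(u)$. Both $S_j$ and $S_i$ have size at least $k$, so
\[
|S_j\cup S_i|=\tfrac12\big(|S_j|+|S_i|+|S_j\triangle S_i|\big)\ge k+D_i/2 .
\]
A vertex of $S_j$ that does not precede $u$ is born at $j$, and there are at most $\nu_j$ of these. A vertex of $S_i$ that does not precede $u$ lies in $B'$ or is born at $i$, and there are at most $2y_h$ of these. Hence $|\Gamma(u)|\ge k+D_i/2-\nu_j-2y_h$, that is, $\xi(u)\ge D_i/2-2y_h$. Summing over the $y_h$ vertices of $B'$ proves \eqref{eq:Di}.

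For given $h$ and $u$, at most seven indices $i$ satisfy both $h(i)=h$ and $i^-\le\iota(u)<i$. Summing \eqref{eq:Di} over $i$ and using \eqref{eq:sums}, we obtain
\[
\sum_{i=1}^MD_i\le5\cdot\tfrac43My+\sum_{h\ge0}\frac{14\,\Xi}{2^hy}\le7My+\frac{28\,\Xi}y .
\]
This is a).

For b), we have $|S_M|=k_2$. List $S_M$ in the order $\prec$, and let $u$ be its $j$-th element, where $j>k_1$. The vertices of $S_0$ come first in the order, so $u\notin S_0$. Also $|\Gamma(u)|\ge j-1$, so $\xi(u)\ge j-1-k_1$. Therefore
\[
q\,\Xi\ge q\binom{k_2-k_1}2\ge\frac{g(gs-1)}2\ge\frac25g^2s.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cost}
For every snapshot sequence,
\[
q|F|\ge q\binom{k_1}2+\sum_{i=1}^M\big(L\nu_i+5\ell D_i\big)+\Big(\frac32M-4\Big)qy^2+\frac{g^2s}5 .
\]
\end{lemma}

\begin{proof}
Since $qk\ge L+4qy$, equations \eqref{eq:sums} and \eqref{eq:F} give
\[
q|F|\ge q\binom{k_1}2+L\sum_i\nu_i+(2M-4)qy^2+q\,\Xi .
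\]
We use half of the last term for each part of Lemma~\ref{lem:excess}. By part a) and $qy\ge300\ell$,
\[
\tfrac12q\,\Xi\ge\frac{qy}{56}\sum_iD_i-\tfrac18Mqy^2\ge5\ell\sum_iD_i-\tfrac18Mqy^2 .
\]
It remains to check that $\frac12q\,\Xi+\frac38Mqy^2\ge g^2s/5$. If $t_M=R$, this follows from part b). Otherwise $M=M^*\ge L^2\ge g^2$, and it follows from $qy^2\ge s$.
\end{proof}

\subsection{Summing over snapshot sequences}

\begin{proof}[Proof of Proposition~\ref{prop:gateways}]
Every gateway is the first set of a snapshot sequence with $F\cap E=\varnothing$. By Lemma~\ref{lem:avoid},
\begin{equation}\label{eq:firstmoment}
\E|\W|\le e^{3s}\sum_{(S_0,\dots,S_M)}e^{-q|F|},
\end{equation}
where the sum is over all snapshot sequences.

Given $S_0,\dots,S_{i-1}$, the set $S_i$ is determined by three pieces of data. They are an index $j<i$ attaining the minimum in $D_i$, the set $S_i\setminus U_{i-1}$ of size $\nu_i$, and the set $(S_i\triangle S_j)\cap U_{i-1}$ of size at most $D_i$. Since $|U_{i-1}|\le L^3s$,
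\[
\sum_{S_i}e^{-L\nu_i-5\ell D_i}\le M^*\,(1+1/d)^n\,(1+L^{-5})^{L^3s}\le M^*e^{2s}\le e^{qy^2/2}.
\]
Insert Lemma~\ref{lem:cost} into \eqref{eq:firstmoment}. For each $M$, sum over $S_M,S_{M-1},\dots,S_1$ in turn, and then over the $\binom n{k_1}$ choices of $S_0$. This yields
\[
\E|\W|\le e^{3s}N(k_1)\,e^{-g^2s/5}\sum_{M\ge1}e^{-(M-4)qy^2}\le2e^{3s+3qy^2}N(k_1)\,e^{-g^2s/5}.
\]
The proposition follows because $qy^2=O(\ell^2s)$.
\end{proof}

\section{Trapping at the reconstruction density}\label{sec:trap}

We now combine the two previous sections. The parameter $r$ sets the tradeoff between the running time and the size that can be reached.

\begin{theorem}\label{thm:general}
There is an absolute constant $C_2$ such that the following holds for both random graphs of Section~\ref{s:chains}. Let $\Lambda\ge1$ and $r\ge\ell$ satisfy $r^2s\ge\log n$ and
\[
g:=C_2\sqrt{r(r+\log\Lambda)}\le L .
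\]
Then for any annealing chain with fugacities at most $\Lambda$, with probability at least $1-4e^{-r^2s}$,
\[
|X_t|<(L+2g)s\qquad\text{for all }t\le e^{r^2s}.
\]
\end{theorem}

\begin{proof}
We take $C_2\ge1400$. Then \eqref{eq:r} holds, and the definitions give
\[
k_1-k_-\le1300\,rs,\qquad k_2\le(L+2g)s .
\]
By Lemma~\ref{lem:free}, Proposition~\ref{prop:gateways} and Markov's inequality, with probability at least $1-2e^{-r^2s}$ the graph satisfies \eqref{eq:free} and
\begin{equation}\label{eq:Wsmall}
|\W|\le N(k_1)\exp\big((C_1+1)r^2s-g^2s/5\big).
\end{equation}
Fix such a graph.

Suppose that the chain reaches size $k_2$ by time $T$. Let $t$ be the last time before it first does so at which $|X_t|=k_1$. An exchange can be carried out by deleting at most $\lfloor s\rfloor$ vertices one at a time and then adding as many. The trajectory after time $t$ therefore gives a route of independent sets, and $X_t\in\W$.

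By Lemma~\ref{lem:drift}, Proposition~\ref{prop:hit} and \eqref{eq:Wsmall}, the probability that the chain visits $\W$ by time $T$ is at most
\[
e^{-r^2s}+\exp\Big(s\big[(C_1+5)r^2+1300\,r(7r+\log\Lambda)-g^2/5\big]\Big).
\]
This is at most $2e^{-r^2s}$ when $C_2$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Take $r=\ell$. Then \eqref{eq:r} holds for large $n$, and $T\ge e^{n/d}$. By Lemmas~\ref{lem:free} and~\ref{lem:drift}, with high probability $\tau\le n$ and $\sigma>T$. On this event $|X_t|>k_-\ge(L-8\ell)s$ for all $n\le t\le T$.

For the upper bound take $C=2C_2$, and note that $r+\log\Lambda=\log(\Lambda\log d)$. If $g\le L$, apply Theorem~\ref{thm:general}. If $g>L$, the claimed bound exceeds $3Ls$, whereas with high probability the graph has no independent set larger than $2Ls$ \cite{Bol81}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
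We may assume that $K\ge1$. Put $\Lambda=n^{2K}$. Whenever $\lambda_t>\Lambda$, raise the deletion probability $b_t$ to $a_t/\Lambda$. The result is an annealing chain with fugacities $\min(\lambda_t,\Lambda)$. It can be coupled to agree with the original chain for $n^K$ steps, except with probability $n^K/\Lambda=o(1)$.

Apply Theorem~\ref{thm:general} to the new chain with
\[
r=\max\Big(\ell,\sqrt{K(\log n)/s}\Big).
\]
Then $e^{r^2s}\ge n^K$ and $g^2=O(r\log n)$. If $r=\ell$, then $g^2=o(L^2)$ because $L\ge(\log n)^{1/2+\varepsilon}$. Otherwise $s\le K\log n$, so $L\sim\log n$ and $g=O((\log n)^{3/4})$. In both cases $g=o(L)$. Finally, $Ls=(1+o(1))\log_{1/(1-p)}(np)$.
\end{proof}

\section{Random graph with a planted independent set}\label{sec:planted}

\begin{proof}[Proof of Theorem~\ref{thm:planted}]
Here $q=\log2$. We may assume that $K\ge1$ and $\delta\le(1-\gamma)/4$. As in the previous proof, we may also assume that the chain is an annealing chain with fugacities at most $\Lambda=n^{2K}$. Choose $r$ so that $r^2s=K\log n$, and let $g$ be as in Theorem~\ref{thm:general}. Then
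\[
r=\Theta(\sqrt{\log n}),\qquad k_2=\log_2n+O((\log n)^{3/4}),\qquad k_2-k_-=O((\log n)^{3/4}).
\]
Deleting edges preserves \eqref{eq:free}, so with high probability all the results of Section~\ref{sec:law} apply to $G$. In particular $\sigma>T$ with high probability.

Put $J=\lceil\delta\log_2n\rceil$ and $\rho=n^{\gamma-1}$. Any fixed set $A$ lies in $\Pi$ with probability at most $\rho^{|A|}$. Stop the chain as soon as $|X_t|=k_2$ or $|X_t\cap\Pi|=J$. Neither value can be skipped, since each step adds at most one vertex. We show that each way of stopping is unlikely before time $T$.

\emph{Stopping at size $k_2$.} Call a set \emph{thin} if it has at most $J$ vertices in $\Pi$. If the chain stops at size $k_2$, then it has visited the first set of a route whose sets are all thin and independent. Let $\W'$ be the family of such first sets.

Fix a snapshot sequence, with its sets $U$ and $F$, and let $A=U\cap\Pi$. Each $\Gamma(u)$ is contained in the union of two snapshots. So if all the snapshots are thin, at most $2J|A|$ pairs of $F$ lie inside $A$. Every other pair of $F$ is an edge independently with probability $1/2$. The probability that all the snapshots are thin and independent is therefore at most
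\[
\sum_{A\subseteq U}\rho^{|A|}\,2^{-|F|+2J|A|}=2^{-|F|}\,(1+\rho4^J)^{|U|}\le2\cdot2^{-|F|},
\]
because $\rho4^J\le4n^{-(1-\gamma)/2}$ and $|U|\le L^3s$. This bound can replace Lemma~\ref{lem:avoid} in \eqref{eq:firstmoment}, so Proposition~\ref{prop:gateways} holds for $\W'$. The calculation in the proof of Theorem~\ref{thm:general} then shows that the chain visits $\W'$ by time $T$ with probability $o(1)$.

\emph{Stopping at overlap $J$.} For $j\le k_2$, let $\mathcal A_j$ be the family of independent sets of size $j$ with exactly $J$ vertices in $\Pi$. For some $c=c(\gamma,\delta)>0$,
\[
\E|\mathcal A_j|\le\binom nj\binom jJ\rho^J\,2^{-\binom j2+\binom J2}\le N(j)\big(k_2\,\rho\,2^{J/2}\big)^J\le N(j)\,e^{-2c\log^2n}.
\]
So with high probability $|\mathcal A_j|\le N(j)e^{-c\log^2n}$ for all $j\le k_2$. By Proposition~\ref{prop:hit}, the probability of visiting one of these families by time $T$ and before time $\sigma$ is at most
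\[
k_2\,e^{-c\log^2n}\,e^{4r^2s}\big(e^{7r}\Lambda\big)^{k_2-k_-}=\exp\Big(O\big((\log n)^{7/4}\big)-c\log^2n\Big)=o(1).
\]
Hence with high probability $|X_t|<k_2$ and $|X_t\cap\Pi|\le J-1$ for all $t\le n^K$.
\end{proof}

\section{Technical lemmas about the random graph}\label{sec:tech}

For the regular graph we use the configuration model \cite{Bol80}, in which the $dn$ half-edges are paired uniformly at random. Conditioned on being simple, the resulting graph is uniform. For fixed $d$ the probability of being simple is bounded away from zero, so for large $n$ the conditioning multiplies probabilities by at most $e^s$.

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Fix a set $S$ of size $j\le k_0$, and let $Y$ be its number of free vertices. In $G(n,p)$, the variable $Y$ is binomial with parameters $n-j$ and $e^{-qj}$.

In the configuration model, condition on the number $i\le dj$ of half-edges outside $S$ that are paired with half-edges of $S$. They form a uniformly random $i$-subset of the $d(n-j)$ half-edges outside $S$. The indicators of such a subset are negatively associated, and so are decreasing functions of disjoint blocks of them \cite{JP}. Thus $Y$ is a sum of negatively associated indicators, to which the Chernoff bound applies \cite{DR}. Since $j/n\le L/d$, each vertex outside $S$ is free with probability at least
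\[
\Big(1-\frac j{n-j-1}\Big)^d\ge\big(1-O(L^2/d)\big)e^{-qj}.
\]

In both models, then, the (conditional) mean $m$ of $Y$ is at least $(1-\frac1{2L})ne^{-qj}$. It follows that $f_j\le(1-\frac1{2L})m$ and $m\ge\frac12e^{6r}s$. Using $L\le e^r$,
\[
\P(Y<f_j)\le\exp\Big(-\frac m{8L^2}\Big)\le\exp\Big(-\frac{e^{4r}s}{16}\Big).
\]
There are at most $(en/k_0)^{k_0}\le e^{L^2s}$ sets of size at most $k_0$. Since $e^{4r}/16\ge L^2+r^2+1$, a union bound proves the lemma, with a factor $e^s$ to spare for the conditioning.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:avoid}]
In $G(n,p)$ the probability is exactly $e^{-q|F|}$.

In the configuration model, order $U$. For $u\in U$, let $F_u$ be the set of later vertices $v$ with $\{u,v\}\in F$. Go through the vertices of $U$ in order, and reveal one at a time the partners of their unpaired half-edges. There are at most $d|U|$ steps. Call a step \emph{internal} if the partner belongs to a vertex of $U$. Given the past, this has probability at most $2|U|/n$.

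Let $z=\lceil\sqrt d\,s\rceil$. The probability that there are at least $z$ internal steps is at most
\[
\binom{d|U|}z\Big(\frac{2|U|}n\Big)^z\le\Big(\frac{2eL^6}{\sqrt d}\Big)^z\le e^{-z}\le e^{-q|F|},
\]
where the last inequality uses $q|F|\le L^6s$.

For a step $i$ taken from $u$, let $\pi_i$ be the conditional probability that the partner belongs to $F_u$. Because $(1-\pi)e^\pi\le1$, the process
\[
\exp(\pi_1+\dots+\pi_i)\,\mathbf 1\{\text{no pair of $F$ has become an edge by step $i$}\}
\]
is a supermartingale with initial value $1$.

Suppose that there are fewer than $z$ internal steps. Then every step from $u$ has $\pi_i\ge(d|F_u|-z)/(dn)$. The number of steps from $u$ is $d-z_u$, where $z_u$ counts the half-edges of $u$ that were revealed as partners, and $\sum_uz_u<z$. Hence
\[
\sum_i\pi_i\ge\sum_{u\in U}(d-z_u)\frac{|F_u|}n-\frac{z|U|}n\ge q|F|-\frac{2z|U|}n\ge q|F|-s .
\]
By Markov's inequality, the probability that there are fewer than $z$ internal steps and $F\cap E=\varnothing$ is at most $e^{s-q|F|}$. Adding the two cases and conditioning on simplicity gives the bound $e^s(e^s+1)e^{-q|F|}\le e^{3s-q|F|}$.
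\end{proof}

\end{document}
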